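\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\SS}{\mathbb S}
\newcommand{\pp}{\partial}
\newcommand{\zb}{{\bar z}}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[No finite-time blow-up with a higher degree bubble]{Nonexistence of finite-time blow-up with a single bubble of higher degree for the harmonic map flow into the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the harmonic map flow
\[
u_t=\Delta_g u+|\nabla u|_g^2\,u,\qquad u:\Sigma\times[0,T)\to\SS^2,
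\]
on an arbitrary Riemannian surface. We prove that a finite-time singularity formed by a single bubble has degree $\pm1$, and that bubbles of the same orientation cannot collide side by side in finite time. More generally, if only one orientation concentrates at a singular point, then along a sequence of times the outermost bubble has degree $\pm1$ and all the remaining lost energy sits at its center. No symmetry and no blow-up rate are assumed. The obstruction is the reduced equation of a square integrable kernel function which a bubble of higher degree has and a bubble of degree one lacks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\Sigma,g)$ be a Riemannian surface and $T<\infty$. We consider smooth solutions $u:\Sigma\times[0,T)\to\SS^2\subset\R^3$ of
\begin{equation}\label{flow}
u_t=\Delta_g u+|\nabla u|_g^2\,u
\end{equation}
such that
\begin{equation}\label{finite}
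\sup_{t<T}\int_\Sigma|\nabla u|^2+\int_0^T\!\!\int_\Sigma|u_t|^2<\infty .
\end{equation}
Condition \eqref{finite} holds on closed surfaces, for the Dirichlet problem with fixed boundary data, and for the finite energy Cauchy problem in $\R^2$. The flow was introduced by Eells and Sampson \cite{ES}. By the work of Struwe \cite{Struwe} (see Chang \cite{Chang} for the Dirichlet problem), $u$ extends smoothly to $t=T$ away from finitely many points. At each of these singular points $p$ a positive amount of energy
\[
E_p=\lim_{r\to0}\lim_{t\to T}\frac12\int_{B_r(p)}|\nabla u|^2
\]
is lost. Along suitable sequences of times it is carried by finitely many bubbles, that is, nonconstant harmonic maps $\SS^2\to\SS^2$; see Qing \cite{Qing}, Ding--Tian \cite{DT} and Lin--Wang \cite{LW}. A bubble is a rational function of $z$ or of $\zb$, and its energy is $4\pi$ times the absolute value of its degree. For the finer structure of singularities we refer to Topping \cite{Topping1,Topping2}, Jendrej--Lawrie--Schlag \cite{JLS} and Rupflin--Waldron--Woodward \cite{RWW}.

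\medskip

Finite-time blow-up was discovered by Chang, Ding and Ye \cite{CDY} in the corotational class of degree one. The rates predicted by van den Berg, Hulshof and King \cite{BHK} were realized by Rapha\"el and Schweyer \cite{RS1,RS2}. D\'avila, del Pino and Wei \cite{DPW} constructed blow-up at prescribed points without symmetry. In all these constructions the bubble has degree $\pm1$. In the corotational classes of higher degree, finite-time blow-up has been excluded under various hypotheses, while concentration in infinite time does occur. See Angenent--Hulshof \cite{AH}, Grotowski--Shatah \cite{GS}, Guan--Gustafson--Tsai \cite{GGT}, Gustafson--Nakanishi--Tsai \cite{GNT} and Kim--Merle \cite{KM}.

\medskip

This leaves the question whether a bubble of higher degree can blow up in finite time once the symmetry is dropped. To our knowledge the question has remained open, and the corotational results give little indication of the answer. Normalize a holomorphic bubble, in a stereographic coordinate, as a rational function
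\begin{equation}\label{tail}
R(z)=\frac bz+\frac{b_2}{z^2}+\cdots\qquad\text{as }z\to\infty .
\end{equation}
Blow-up in degree one is driven by the interaction of the slow tail $b/z$ with the rest of the map. Corotational symmetry of degree $k\ge2$ forces $b=0$ and removes this interaction. A generic rational function of degree $k$ has $b\ne0$, and feels it fully.

\medskip

We show that the answer is nevertheless negative. In an isothermal coordinate $z=x_1+ix_2$, put
\[
\phi=\tfrac12(u_{x_1}-u\wedge u_{x_2}),\qquad \psi=\tfrac12(u_{x_1}+u\wedge u_{x_2}),
\]
so that $\frac12|\nabla u|^2=|\phi|^2+|\psi|^2$. Holomorphic bubbles have $\psi=0$ and antiholomorphic bubbles have $\phi=0$. We say that \emph{only one orientation concentrates at $p$} if
\begin{equation}\label{H}
\lim_{r\to0}\liminf_{t\to T}\int_{B_r(p)}|\psi|^2=0,
\end{equation}
or if the same holds for $\phi$. This is the case as soon as, along one sequence of times, $E_p$ is carried by bubbles of the same orientation.

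\begin{theorem}\label{thm}
Let $u$ satisfy \eqref{flow} and \eqref{finite}, and let $p$ be an interior singular point at time $T$ at which only one orientation concentrates. Then $E_p=4\pi k$ for an integer $k\ge1$. Moreover, there are times $t_n\uparrow T$, points $\xi_n\to p$, scales $0<\lambda_n\le C(T-t_n)$ and a harmonic map $U$ of degree $\pm1$ such that the maps $u_n(z)=u(\xi_n+\lambda_nz,t_n)$ satisfy
\[
u_n\to U\ \text{ locally uniformly in }\R^2\setminus\{0\},\qquad
\tfrac12|\nabla u_n|^2dx\rightharpoonup\tfrac12|\nabla U|^2dx+4\pi(k-1)\delta_0 .
\]
\end{theorem}

The limit measure has mass $E_p$, so no lost energy lies outside the bubble $U$.

We say that the blow-up at $p$ is \emph{without nesting} if every sequence $t_n\uparrow T$ has a subsequence with the following property. There are $m\ge1$ bubbles $U_i$ of the same orientation and of total energy $E_p$, points $\xi^i_n\to p$ and scales $\lambda^i_n\to0$, such that
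\[
u(\xi^i_n+\lambda^i_nz,t_n)\to U_i\ \text{ in }W^{1,2}_{\rm loc}(\R^2),\qquad
\frac{|\xi_n^i-\xi_n^j|}{\lambda_n^i+\lambda_n^j}\to\infty\quad(i\ne j).
\]
The case $m=1$ is blow-up with a single bubble. There the conditions on orientation and separation are empty, and the bubble may depend on the sequence.

\begin{cor}\label{cor}
If $u$ satisfies \eqref{flow} and \eqref{finite} and blows up at an interior point $p$ without nesting, then $E_p=4\pi$. In particular, there is no finite-time blow-up with a single bubble of degree $k$ when $|k|\ge2$.
\end{cor}

Theorem \ref{thm} makes no claim about the degrees of the inner bubbles of a tower, or about singular points at which both orientations concentrate.

\medskip

The starting point of the proof is the work of Fang, Wei, Zheng and Zhou \cite{FWZZ} on the $H$-system. They take a bubble of degree two as the primary configuration and give each of its extra kernel functions its own reduced equation. These equations are visible only after the largest far-field terms have been made to cancel. In \cite{FWZZ} they can be solved, and they determine the extra parameters of the bubble. We apply the same idea to \eqref{flow} and find a reduced equation which cannot be solved in finite time.

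The bounded kernel of the linearization at a bubble consists of the deformations of $R$ as a rational function; see Chen--Liu--Wei \cite{CLW}. Two of them are the dilation of the domain, $zR'$, and the conformal dilation of the target, $R$. Neither is square integrable when $b\ne0$. In their sum
\begin{equation}\label{Z0}
R+zR'=-\frac{b_2}{z^2}+\cdots
\end{equation}
the slow tails cancel, and this sum vanishes identically only for $R=b/z$. Heuristically, the equation in the direction \eqref{Z0} does not see the force which drives the blow-up. It says that a quantity $M$, comparable to $\lambda^2$ for a bubble of higher degree and size $\lambda$, can vary only slowly. We prove an estimate of the form
\[
|\dot M|\lesssim\lambda^2\Big(\log\frac1\lambda+\|D\psi\|_{L^2}\Big),
\]
which prevents $M$ from reaching zero in finite time. We define $M$ directly in terms of $u$, so no modulation theory is needed and the bubble may degenerate.

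Two further ingredients come from earlier work. The quantity $M$ is a localized form of the angular momentum of the Landau--Lifshitz equation, written as a moment of the topological density by Papanicolaou and Tomaras \cite{PT}. The flow of almost holomorphic maps was studied by Topping \cite{Topping0,Topping1}. The boundedness of $\psi$ up to the singular time, and the resulting continuity of $u(\cdot,T)$, are due to Song and Waldron \cite{SW}. We include the short arguments in the local form that we need.

\medskip

Section \ref{s2} contains preliminary facts, including a bound on the speed of the bubbling region. In Section \ref{s3} we introduce the reduced functional and compute it on rational maps. In Section \ref{s4} we expand the far field of the solution, and in Section \ref{s5} we estimate the reduced functional along the flow. Theorem \ref{thm} and Corollary \ref{cor} are proved in Section \ref{s6}. Two barrier computations are collected in Appendix \ref{app}.

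\medskip

\noindent{\bf Notations.}
\begin{enumerate}
\item From now on, balls, gradients and integrals are Euclidean in an isothermal coordinate, and $g=e^{2\sigma}|dz|^2$.
\item Multiplication by $i$ on $T_u\SS^2$ is $u\wedge\cdot$. We write $\bar ab$ for the Hermitian product, so that $a\cdot b=\re(\bar ab)$.
\item $D$ is the covariant derivative along $u$, with $D_z=\frac12(D_1-iD_2)$ and $D_\zb=\frac12(D_1+iD_2)$.
\item $e=|\phi|^2+|\psi|^2$ is the energy density and $J=|\phi|^2-|\psi|^2$ is the Jacobian.
\item $A\lesssim B$ means $A\le CB$, with $C$ independent of time and of the scales involved.
\end{enumerate}

\section{Preliminary facts}\label{s2}

For $y\in\SS^2$, let $w_y$ be an orientation preserving stereographic coordinate with $w_y(y)=0$ and $w_y(-y)=\infty$. Put $w=w_y\circ u$. In the unit frame of this chart,
\begin{equation}\label{chart}
\phi=\frac{2w_z}{1+|w|^2},\qquad \psi=\frac{2w_\zb}{1+|w|^2},\qquad 1-u\cdot y=\frac{2|w|^2}{1+|w|^2},\qquad \alpha:=\frac{2\im(\bar w\,dw)}{1+|w|^2},
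\end{equation}
and we have $D=d-i\alpha$ and $J\,dx=d\alpha$. Every map satisfies $D_z\psi=D_\zb\phi$. The flow can be written in either of the forms
\begin{equation}\label{weq}
e^{2\sigma}u_t=4D_z\psi,\qquad\quad e^{2\sigma}w_t=\Delta w+\beta w_\zb,\quad \beta=-\frac{8\bar ww_z}{1+|w|^2}.
\end{equation}
Since $\psi$ satisfies $D_t\psi=D_\zb u_t$, for a cut-off function $\zeta(z)$ we have
\begin{align}
\frac d{dt}\int\zeta^2e&=-\int\zeta^2e^{2\sigma}|u_t|^2-2\sum_a\int\zeta\,\pp_a\zeta\;u_t\cdot\pp_au,\label{en}\\
\frac d{dt}\int\zeta^2|\psi|^2&=-\frac12\int\zeta^2e^{2\sigma}|u_t|^2-4\re\int\zeta\zeta_\zb\,\bar\psi u_t .\label{enpsi}
\end{align}
Also $4D_\zb D_z=D_1^2+D_2^2-J$ and $-J\le|\psi|^2$, so that
\begin{equation}\label{bochner}
(e^{2\sigma}\pp_t-\Delta)|\psi|^2+|D\psi|^2\le2|\psi|^4+C|\psi|^2 .
\end{equation}
A reflection of the target exchanges $\phi$ and $\psi$. We therefore assume \eqref{H} as stated.

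\begin{lemma}\label{psibound}
There are $r>0$ and $t_1<T$ such that $\psi$ is bounded and $D\psi$ is square integrable on $B_r(p)\times[t_1,T)$.
\end{lemma}

\begin{proof}
By \eqref{finite} and \eqref{enpsi}, $\int\zeta^2|\psi|^2$ has a limit as $t\to T$. So for any $\varepsilon>0$, \eqref{H} gives a ball on which $\int|\psi|^2\le\varepsilon$ for all $t$ near $T$.

Inequality \eqref{bochner} does not involve $\phi$, and the usual point-picking argument applies. Suppose $\psi$ were unbounded on a smaller cylinder. Rescaling $|\psi|^2$ would give a function $0\le v\le4$ on the unit backward cylinder with $v(0,0)=1$, $(e^{2\sigma}\pp_t-\Delta)v\le Cv$ and $\iint v\le C\varepsilon$. For small $\varepsilon$ this contradicts the mean value inequality. Integrating \eqref{bochner} against a cut-off function then bounds $\iint|D\psi|^2$.
\end{proof}

\begin{lemma}\label{holder}
There are $\varepsilon_1,\kappa>0$ with the following property. If $v\in W^{1,2}(B_{2r},\SS^2)$ satisfies $\int|\nabla v|^2\le\varepsilon_1$ and $|\psi|\le K$, then
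\[
|v(z)-v(z')|\lesssim\big(\|\nabla v\|_{L^2(B_{2r})}+Kr\big)\big(|z-z'|/r\big)^\kappa\qquad\text{for }z,z'\in B_r .
\]
\end{lemma}

\begin{proof}
Let $E(\varrho)=\int_{B_\varrho(z)}e$. Since the energy is small, the isoperimetric inequality gives $|\int_{B_\varrho}J|\lesssim(\int_{\pp B_\varrho}|\nabla v|)^2$ for almost every $\varrho$. As $e=J+2|\psi|^2$, we get $E\lesssim\varrho E'+K^2\varrho^2$. Integrate this and apply Morrey's lemma.
\end{proof}

In particular $u(\cdot,T)$ is continuous at $p$. Put $y_0=u(p,T)$. Let $\delta>0$ be a small absolute constant, to be fixed in the proof of Lemma \ref{speed}. After a translation and a parabolic dilation, we may assume that $p=0$, $T=0$, $\sigma(0)=0$, $|\sigma|\le1$, and that $u$ is smooth on $(\bar B_2\times[-1,0])\setminus\{(0,0)\}$, with
\begin{equation}\label{norm}
|\psi|\le\delta,\qquad\iint|u_t|^2\le\delta^2,\qquad\iint|D\psi|^2<\infty,\qquad|u(\cdot,0)-y_0|\le\delta,\qquad\int_{B_2}|\nabla u(\cdot,0)|^2\le\delta^2 .
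\end{equation}
Then \eqref{enpsi} gives, for every time interval $I$ and every ball $B_\varrho(\xi)$ with $B_{2\varrho}(\xi)\subset B_2$,
\begin{equation}\label{diss}
\int_I\int_{B_\varrho(\xi)}|u_t|^2\lesssim\varrho^2+|I| .
\end{equation}

We define the \emph{bubbling region} by
\[
S(t)=\{z\in\bar B_2:\ u(z,t)\cdot y_0\le0\}.
\]
It shrinks to the origin as $t\to0$. Choose $t_*\in(0,\delta^2)$ such that for $t\in(-t_*,0)$ we have $S(t)\subset B_\delta$, and $|u-y_0|\le2\delta$ and $\int|\nabla u|^2\le2\delta^2$ on $\bar B_2\setminus B_{1/4}$. From now on all times lie in $(-t_*,0)$.

If $|y-y_0|\le\frac12$, then $w_y\circ u$ is bounded outside $S(t)$. The degree $k$ of $u(\cdot,t)$ over the point $-y$ depends neither on $y$ nor on $t$. For every disc $B$ containing $S(t)$ in its interior,
\begin{equation}\label{degree}
\int_BJ=4\pi k+\int_{\pp B}\alpha .
\end{equation}
Take $B=B_r$, and let $t\to0$ and then $r\to0$. This gives $E_p=4\pi k$, so $k\ge1$.

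Let $\bar B_{\lambda(t)}(\xi(t))$ be the smallest closed disc containing $S(t)$. The function $\lambda$ is upper semicontinuous and tends to $0$ as $t\to0$. Since $u(\cdot,t)$ takes the value $-y_0$, it is bounded below by a positive constant on compact time intervals.

\begin{lemma}\label{ext}
Suppose that $S(t)\subset\bar B_\lambda(\xi)$ with $\lambda\le\frac1{100}$, and write $r=|z-\xi|$. Then there is $y_*\in\SS^2$ with $|y_*-y_0|\lesssim\delta$ such that, for $r\le\frac12$ and $K\ge2$,
\[
|u-y_*|\lesssim\frac\lambda r+\delta\,r\log\frac1r,\qquad\quad\int_{B_2\setminus B_{K\lambda}(\xi)}|\nabla u|^2\lesssim K^{-2}+\delta^2 .
\]
The constants are absolute.
\end{lemma}

\begin{proof}
On $B_1\setminus B_\lambda(\xi)$ the function $w=w_{y_0}\circ u$ satisfies $|w|\le1$ and $|w_\zb|\le\delta$. The Cauchy--Pompeiu formula writes $w=g_-+g_++g_0$, with three terms as follows.
\begin{itemize}
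\item $g_-$ is the Cauchy integral over $\pp B_\lambda(\xi)$. For $r\ge2\lambda$ it satisfies $|g_-|+r|\nabla g_-|\lesssim\lambda/r$.
\item $g_+$ is the Cauchy integral over $\pp B_1$. It is $O(\delta)$ in $C^1(B_{3/4})$.
\item $g_0$ is the Cauchy transform of $w_\zb$. Its supremum, its log-Lipschitz constant and $\|\nabla g_0\|_{L^2}$ are all $O(\delta)$.
\end{itemize}
Let $y_*$ be the point with coordinate $g_+(\xi)+g_0(\xi)$. The first estimate is trivial for $r\le2\lambda$.
\end{proof}

The next lemma says that the bubbling region moves and shrinks with bounded speed.

\begin{lemma}\label{speed}
There is $C_1\ge1$ such that, if $S(t_0)\subset\bar B_\lambda(\xi)$ and $\lambda\le\delta$, then for all $t\in(-t_*,0)$
\[
S(t)\subset\bar B_{C_1(\lambda+|t-t_0|)}(\xi).
\]
In particular, letting $t_0\to0$, we have $\lambda(t)\le C_1|t|$.
\end{lemma}

\begin{proof}
We shall choose large constants $K'$ and $K$, in this order, and then $\delta$ small. Put $s=|t-t_0|$ and $\varrho=K(\lambda+s)$. Let $\zeta$ be supported in $B_2\setminus B_\varrho(\xi)$ and equal to $1$ on $B_1\setminus B_{2\varrho}(\xi)$. By \eqref{diss} and \eqref{norm}, on the interval $I$ between $t_0$ and $t$,
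\[
\int_I\big\||\nabla\zeta|\,u_t\big\|_{L^2}\lesssim\sqrt s\,\Big(\frac{\varrho+\sqrt s}{\varrho}+\delta\Big)\lesssim\delta+\frac1K .
\]
Let $X=\sup_I\int\zeta^2e$. Then \eqref{en} and Lemma \ref{ext} give $X\lesssim(\delta+K^{-1})^2+(\delta+K^{-1})\sqrt X$. Hence $X\lesssim(\delta+K^{-1})^2$.

Let $r_*=\max_{z\in S(t)}|z-\xi|\le3\delta$, and suppose that $r_*>4\varrho$. Lemma \ref{ext}, applied at time $t$ with radius $r_*$, shows that $|u-y_0|\le\frac14$ on $\pp B_{K'r_*}(\xi)$ if $K'$ is large and $\delta$ is small. By Lemma \ref{holder}, the oscillation of $u(\cdot,t)$ on the annulus $r_*\le|z-\xi|\le K'r_*$ is at most $C(K')(\delta+K^{-1})\le\frac14$. This annulus meets $S(t)$, which is a contradiction. So we may take $C_1=4K$.
\end{proof}

\section{The reduced functional}\label{s3}

Let $v$ be a smooth map from a disc centered at $0$ into $\SS^2$, let $y\in\SS^2$, and let $k$ be an integer. With $z=re^{i\theta}$, define
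\begin{equation}\label{adef}
\aaa(r)=4\pi k-\int_{B_r}J-\int_0^{2\pi}(1-v\cdot y)\,d\theta,\qquad\quad
Z=z\phi-\zb\psi-\big(y-(y\cdot v)v\big).
\end{equation}
For a holomorphic map, $Z$ is the kernel function \eqref{Z0}, by part (b) of the next lemma.

\begin{lemma}\label{ident}
\begin{enumerate}
\item[(a)] Along any smooth family of maps, with $y$ fixed, $\pp_t\aaa(r)=-\int_0^{2\pi}\pp_tv\cdot Z\,d\theta$.
\item[(b)] Suppose that $v\ne-y$ on $\pp B_r$ and that $v|_{B_r}$ has degree $k$ over $-y$. Then on $\pp B_r$, with $w=w_y\circ v$,
\[
Z=\frac{2(1-i\pp_\theta)w}{1+|w|^2},\qquad\quad\aaa(r)=-2\int_0^{2\pi}\frac{\re\big(\bar w\,(1-i\pp_\theta)w\big)}{1+|w|^2}\,d\theta .
\]
\item[(c)] $D_\zb Z=-iD_\theta\psi-(1-v\cdot y)\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v_\theta=i(z\phi-\zb\psi)$. By Stokes' theorem,
\[
\pp_t\int_{B_r}J=\int_0^{2\pi}(i\pp_tv)\cdot v_\theta\,d\theta=\int_0^{2\pi}\pp_tv\cdot(z\phi-\zb\psi)\,d\theta,
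\]
which gives (a). In the chart, the vector $(y\cdot v)v-y$ is $2w/(1+|w|^2)$. So (b) follows from \eqref{chart} and \eqref{degree}. Finally $D_\zb\big((y\cdot v)v-y\big)=(v\cdot y)\psi$, and
\[
D_\zb(z\phi-\zb\psi)=zD_z\psi-\zb D_\zb\psi-\psi=-iD_\theta\psi-\psi .
\]
This gives (c).
\end{proof}

The operator $1-i\pp_\theta$ multiplies $e^{in\theta}$ by $n+1$. It therefore annihilates the whole mode $e^{-i\theta}$, which contains both the tail $b/z$ and the term $\zb$ that acts on it. This is the basic cancellation of the paper.

We now compute the integral of $\aaa$ on the possible blow-up limits. A \emph{configuration} consists of the following data:
\begin{itemize}
\item a rational function $R$ with $R(\infty)=0$ and $|R|\le1$ outside $B_1$, where $R\equiv0$ is allowed;
\item points $a_1,\dots,a_m\in\bar B_1$, not necessarily distinct, with $\deg R+m=k$.
\end{itemize}
Let $v=w_{y_0}^{-1}\circ R$, with Jacobian $J_R$. Put $\nu=J_R\,dx+4\pi\sum\delta_{a_i}$, and for $\eta\in\C$
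\begin{equation}\label{mdef}
\mm(\eta)=\int_0^\infty\Big(4\pi k-\nu(B_r(\eta))-\int_0^{2\pi}\big(1-v(\eta+re^{i\theta})\cdot y_0\big)\,d\theta\Big)\,r\,dr .
\end{equation}
By Lemma \ref{ident}(b), the bracket is $O(r^{-4})$ at infinity.

\begin{lemma}\label{positive}
\begin{enumerate}
\item[(a)] $\mm(\eta)\ge0$. Equality holds only if $R=b/(z-\eta)$ for some $b\in\C$ and all $a_i=\eta$.
\item[(b)] There are $C_0,L_0\ge1$, depending only on $k$, such that $\mm(0)\le C_0$, and $\mm(\eta)\ge\mm(0)+1$ for $|\eta|\ge L_0$.
\item[(c)] If $0<\varepsilon<1$, $|R|\le1$ outside $B_\varepsilon$ and all $a_i\in\bar B_\varepsilon$, then $\mm(0)\le C_0\varepsilon^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Translate $\eta$ to $0$. Let $\aaa_R$ be the function \eqref{adef} for $v$, with $y=y_0$ and with $\deg R$ in place of $k$. Then
\[
\mm(0)=\int_0^\infty\aaa_R\,r\,dr+2\pi\sum|a_i|^2 .
\]
For $0<\tau\le1$, let $R_\tau(z)=\tau^{-1}R(z/\tau)$, with corresponding map $v_\tau$ and field $Z_\tau$. Since $\tau\pp_\tau R_\tau=-(R_\tau+zR_\tau')$, we have $\tau\pp_\tau v_\tau=-Z_\tau$. Lemma \ref{ident}(a) gives
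\[
\tau\pp_\tau\aaa_{R_\tau}(r)=\int_0^{2\pi}|Z_\tau|^2\,d\theta .
\]
As $\tau\to0$, the poles of $R_\tau$ tend to $0$, and $R_\tau\to b/z$ smoothly on $\pp B_r$, with $b$ as in \eqref{tail}. So $\aaa_{R_\tau}(r)\to0$ by Lemma \ref{ident}(b). Hence $\aaa_R(r)\ge0$ for every $r$, and equality forces $R+zR'\equiv0$.

(b) Cauchy's estimates control the expansion \eqref{tail} uniformly on $|z|\ge2$. This gives $\mm(0)\le C_0$ and $\int|z|\,d\nu\le C_0$. By Fubini's theorem,
\[
\mm(\eta)=\lim_{\varrho\to\infty}\Big(\frac12\int\min(|z-\eta|,\varrho)^2\,d\nu-\int_{B_\varrho(\eta)}(1-v\cdot y_0)\Big).
\]
Since $1-v\cdot y_0=O(|z|^{-2})$, it follows that $\mm(\eta)=\mm(0)+2\pi k|\eta|^2-\int\re(\bar\eta z)\,d\nu$. This proves (b).

(c) This follows from (b) by scaling.
\end{proof}

\section{Expansion of the far field}\label{s4}

Let $\Lambda>0$ be small, and set
\begin{equation}\label{scales}
\ell=\log\frac1\Lambda,\qquad\rho=\sqrt{\Lambda/\ell},\qquad L=L_0+2C_1 .
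\end{equation}
We call $(\xi,t_0)$ \emph{admissible} if $\lambda(t_0)\le\Lambda$ and $|\xi-\xi(t_0)|\le2L\Lambda$. As $\Lambda\to0$, admissible pairs tend to $(0,0)$. In this section we fix such a pair. All constants are independent of it and of $\Lambda$.

We replace the coordinate $z$ by $e^{\sigma(\xi)}\big[(z-\xi)+\sigma_z(\xi)(z-\xi)^2\big]$, and again call it $z=re^{i\theta}$. The new conformal factor satisfies
\begin{equation}\label{sig}
r^j|\nabla^j(e^{-2\sigma}-1)|\lesssim r^2\qquad\text{for each }j\ge0 .
\end{equation}
Fix a smooth nonincreasing function $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\chi_0(r/\rho)$, and
\begin{equation}\label{ydef}
y=y(\xi,t_0)=\frac{\int\chi\,u(\cdot,t_0)}{\big|\int\chi\,u(\cdot,t_0)\big|}.
\end{equation}
For $t\le t_0$, write $s=t_0-t$ and $\lambda_s=\Lambda+s$. By Lemma \ref{speed}, $S(t)\subset\{r\le C\lambda_s\}$.

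\begin{lemma}\label{osc}
For small $r$ and $s$ we have $|u(z,t)-y|\lesssim W$, where
\[
W=\frac{\lambda_s}r+r\log\frac1r+\sqrt{\lambda_s}\,\log\frac1{\lambda_s}.
\]
\end{lemma}

\begin{proof}
Let $y_*(t)$ be given by Lemma \ref{ext} with radius $C\lambda_s$, and put $\varrho=\sqrt{\lambda_s}$. At each of the times $t$ and $t_0$, the mean of $u$ over $B_\varrho$ differs from the corresponding $y_*$ by $O(\varrho\log\frac1\varrho)$. By \eqref{diss}, the two means differ from each other by at most $C\sqrt s\,(\varrho+\sqrt s)/\varrho\lesssim\sqrt s$.

In the same way, the $\chi$-weighted mean of $u(\cdot,t_0)$ differs from $y_*(t_0)$ by $O(\Lambda/\rho+\rho\ell)=O(\sqrt{\Lambda\ell})$. In particular $y$ is well defined and $|y-y_0|\le\frac12$. The lemma now follows from Lemma \ref{ext} at time $t$.
\end{proof}

Put $w=w_y\circ u$ and $f=w_\zb$, and write $w=\sum w_n(r,t)e^{in\theta}$ and $f=\sum f_n(r,t)e^{in\theta}$. We work in the region
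\[
\mathcal R=\{(z,t):\ s\ge0,\ C_2\lambda_s\le r\le r_0\},
\]
where $C_2\ge2$ is large and $r_0$ is small, both fixed. Around a point of $\mathcal R$, consider the backward parabolic cylinder of radius $r/4$. It does not meet the bubbling region, and on it $|w|\lesssim W\lesssim1$ and $|f|\lesssim1$.

By \eqref{weq}, $w$ solves a linear parabolic equation whose first order coefficient $-8\bar wf/(1+|w|^2)$ is bounded. Interior $L^p$ and Schauder estimates give $r^j|\nabla^jw|\lesssim W$, and hence $r^{j+1}|\nabla^j\beta|\lesssim W^2$. Next, $f$ solves the linear equation $f_t=\pp_\zb\big[e^{-2\sigma}(4f_z+\beta f)\big]$, so $r^j|\nabla^jf|\lesssim1$. Together with \eqref{sig}, this shows that in $\mathcal R$
\begin{equation}\label{feq}
f_t-\Delta f=G,\qquad|G|+|\pp_\theta G|\lesssim\frac{W^2}{r^2}\lesssim\frac{\lambda_s^2}{r^4}+\frac{\lambda_s\log^2\lambda_s}{r^2}+\log^2r .
\end{equation}

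\begin{lemma}\label{fmodes}
At time $t_0$, with $r_1=C_2\Lambda$, we have
\begin{align}
\|\pp_\theta f\|_{L^2(d\theta)}&\lesssim\gamma(r):=\frac\Lambda r+r\log\frac1r&&\text{for }r_1\le r\le r_0,\label{f1}\\
|f_2|&\lesssim\Lambda\ell^2&&\text{for }\rho\le r\le2\rho.\label{f2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal L_n=\pp_t-\pp_r^2-r^{-1}\pp_r+n^2r^{-2}$. Put $q_1=\|\pp_\theta f\|_{L^2(d\theta)}$ and $q_2=|f_2|$. The function $\pp_\theta f$ has mean zero on circles. So \eqref{feq} and Wirtinger's inequality give $\mathcal L_nq_n\lesssim W^2/r^2$ wherever $q_n>0$, for $n=1,2$. Both $q_n$ are bounded in $\mathcal R$.

By Young's inequality, $\lambda_sr^{-2}\log^2\lambda_s\lesssim\lambda_s^{2/3}r^{-2}\le\lambda_s^2r^{-4}+r^{-1}$. Also $r\ge\lambda_s\ge\Lambda$ in $\mathcal R$. So we have both of the bounds
\[
\frac{W^2}{r^2}\lesssim\frac{\lambda_s^2}{r^4}+\frac1r,\qquad\quad\frac{W^2}{r^2}\lesssim\frac{\lambda_s^2}{r^4}+\ell^2\Big(\frac{\lambda_s}{r^2}+1\Big).
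\]
Consider the barriers
\begin{equation}\label{barriers}
\Gamma_1=\frac{\lambda_s}r-\frac{\lambda_s^2}{r^2}+r\log\frac1r,\qquad\quad
\Gamma_2=\frac{\lambda_s^2}{r^2}\log\frac r\Lambda+\ell^2\Big(\lambda_s+r^2\log\frac1r\Big).
\end{equation}
By Appendix \ref{app}, $\mathcal L_n\Gamma_n\gtrsim W^2/r^2$. The parabolic boundary of $\mathcal R$ consists of the sets $r=C_2\lambda_s$ and $r=r_0$, and $\Gamma_n\gtrsim1$ there. The maximum principle gives $q_n\lesssim\Gamma_n$. Now set $s=0$, and use $\rho^2=\Lambda/\ell$.
\end{proof}

We write $\|\cdot\|_\theta$ for the $H^1(d\theta)$ norm on the circle of radius $r$. Note that
\begin{equation}\label{W0}
W\lesssim\frac\Lambda r+\sqrt\Lambda\,\ell\qquad\text{for }s=0,\ r\le2\rho .
\end{equation}

\begin{prop}\label{wmodes}
At time $t_0$ and for $r_1\le r\le2\rho$,
\[
w=w_{-1}e^{-i\theta}+w_1e^{i\theta}+\tilde w,\qquad|w_1|\lesssim r,\qquad\|\tilde w\|_\theta\lesssim\frac{\Lambda^2}{r^2}+\Lambda\ell .
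\]
\end{prop}

\begin{proof}
The relation $f=w_\zb$ reads $(r^{-n}w_n)'=2r^{-n}f_{n+1}$. We have $\|w\|_\theta\lesssim1$ at $r=r_1$ and at $r=r_0$. For $n\ne-1$, the mode $f_{n+1}$ is controlled by \eqref{f1}.

For $n=1$, integration from $r_0$ gives $|w_1|/r\lesssim1+\int_r^{r_0}\gamma(\varrho)\varrho^{-1}d\varrho\lesssim1$. We integrate the modes $n\ge2$ from $r_0$ and the modes $n\le-2$ from $r_1$. Minkowski's inequality gives
\[
\Big\|\sum_{|n|\ge2}w_ne^{in\theta}\Big\|_\theta\lesssim r^2+\int_r^{r_0}\frac{r^2}{\varrho^2}\gamma\,d\varrho+\frac{r_1^2}{r^2}+\int_{r_1}^r\frac{\varrho^2}{r^2}\gamma\,d\varrho\lesssim\frac{\Lambda^2}{r^2}+\Lambda+r^2\ell^2 ,
\]
and $r^2\ell^2\lesssim\Lambda\ell$.

For $n=0$ we get $|w_0(r)-w_0(\rho)|\lesssim\int_{r_1}^{2\rho}\gamma\lesssim\Lambda\ell$. By \eqref{ydef}, the component of $\int\chi u$ orthogonal to $y$ vanishes, that is, $\int\chi\,w/(1+|w|^2)=0$. The disc $B_{r_1}$ contributes $O(\Lambda^2)$ to this integral. Outside it, $w/(1+|w|^2)=w+O(W^3)$, and $\int_{B_{2\rho}\setminus B_{r_1}}W^3\lesssim\Lambda^2$ by \eqref{W0}. Hence $\rho^2|w_0(\rho)|\lesssim\Lambda^2+\rho^2\Lambda\ell$, and so $|w_0(\rho)|\lesssim\Lambda\ell$.
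\end{proof}

\section{Estimates for the reduced functional}\label{s5}

For an admissible pair $(\xi,t)$, define
\begin{equation}\label{Mdef}
M_\Lambda(\xi,t)=\int_0^\infty\chi\,\aaa(r)\,r\,dr .
\end{equation}
Here $\aaa$ is the function \eqref{adef} of the map $u(\cdot,t)$, in the coordinate centered at $\xi$ and with $y=y(\xi,t)$. The integral depends on $y$ only through the term $y\cdot\int\chi u$. So \eqref{ydef} maximizes it over $y\in\SS^2$, and we may keep $y$ fixed when differentiating in $t$.

\begin{prop}\label{slow}
For small $\Lambda$ and every admissible pair,
\[
|\pp_tM_\Lambda(\xi,t)|\lesssim\Lambda^2\big(\ell+\|D\psi(\cdot,t)\|_{L^2(B_1)}\big).
\]
\end{prop}

\begin{proof}
By Lemma \ref{ident}(a) and \eqref{weq}, $\pp_tM_\Lambda=-4\int\chi e^{-2\sigma}D_z\psi\cdot Z$. We integrate by parts and use Lemma \ref{ident}(c). This gives $\frac14\pp_tM_\Lambda=I_1+I_2+I_3$, where
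\[
I_1=\int\chi\big[\im(\bar\psi D_\theta\psi)-(1-u\cdot y)|\psi|^2\big],\qquad
I_2=\re\int\chi_\zb\,\bar\psi Z,\qquad
I_3=\int\chi\,(1-e^{-2\sigma})\,D_z\psi\cdot Z .
\]

{\bf $\bullet$ Estimate of $I_1$.} On $B_{r_1}$ we have $|D_\theta\psi|\lesssim\Lambda|D\psi|$. So this disc contributes $O(\Lambda^2\|D\psi\|_{L^2}+\Lambda^2)$. For $r\ge r_1$, \eqref{chart} shows that the bracket in $I_1$ equals $4\im(\bar f\pp_\theta f)+O(W^2)$. The mean of $f$ does not contribute to $\int\bar f\pp_\theta f\,d\theta$. By \eqref{f1} and \eqref{W0}, this region contributes at most
\[
C\int_{r_1}^{2\rho}(\gamma^2+W^2)\,r\,dr\lesssim\Lambda^2\ell+\rho^4\ell^2+\Lambda\ell^2\rho^2\lesssim\Lambda^2\ell .
\]

{\bf $\bullet$ Estimate of $I_2$.} The function $\chi_\zb=\frac12e^{i\theta}\pp_r\chi$ is supported in $\rho\le r\le2\rho$. There, Proposition \ref{wmodes} gives $\|\tilde w\|_\theta\lesssim\Lambda\ell$ and $\|(1-i\pp_\theta)w\|_{L^2(d\theta)}\lesssim\rho$. Also $\gamma\lesssim\rho\ell$ and $W^2\lesssim\Lambda\ell^2$. By Lemma \ref{ident}(b),
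\[
\int_0^{2\pi}e^{i\theta}\bar\psi Z\,d\theta=8\pi\sum_n(n+1)\,\overline{f_{n+1}}\,w_n+O(\Lambda\ell^2\rho).
\]
The term $n=-1$, which contains the largest mode of both $f$ and $w$, is absent. The term $n=1$ is $O(\Lambda\ell^2\rho)$ by \eqref{f2}. The sum of the remaining terms is $O(\gamma\|\tilde w\|_\theta)=O(\Lambda\ell^2\rho)$ by \eqref{f1}. Therefore $|I_2|\lesssim\Lambda\ell^2\rho^2=\Lambda^2\ell$.

{\bf $\bullet$ Estimate of $I_3$.} We have $|Z|\lesssim1+r|\nabla u|$ on $B_{r_1}$, and $|Z|\lesssim W$ outside it. By \eqref{W0},
\[
\|r^2Z\|_{L^2(B_{2\rho})}\lesssim\Lambda^3+\Lambda\rho^2+\sqrt\Lambda\,\ell\rho^3\lesssim\Lambda^2 .
\]
So \eqref{sig} gives $|I_3|\lesssim\Lambda^2\|D\psi\|_{L^2}$.
\end{proof}

\begin{prop}\label{limit}
Let $\Lambda_n\to0$ and $\lambda(t_n)\le\Lambda_n$, and put $v_n(z)=u(\xi(t_n)+\Lambda_nz,t_n)$ in the original coordinate. After passing to a subsequence, there is a configuration $(R,\{a_i\})$ such that
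\begin{enumerate}
\item[(a)] $v_n\to w_{y_0}^{-1}\circ R$ locally uniformly off a finite set, and $\frac12|\nabla v_n|^2dx\rightharpoonup\nu$. The convergence is locally uniform in $\C\setminus\{a_i\}$.
\item[(b)] If $|\eta_n|\le2L$ and $\eta_n\to\eta$, then $\Lambda_n^{-2}M_{\Lambda_n}\big(\xi(t_n)+\Lambda_n\eta_n,\,t_n\big)\to\mm(\eta)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The maps $v_n$ have bounded energy and satisfy $|\psi|\le\Lambda_n$. By Lemma \ref{holder}, a subsequence converges weakly in $W^{1,2}_{\rm loc}$, and locally uniformly off the finite set where energy concentrates. The limit is holomorphic with finite energy, so it is given by a rational function $R$.

Where the convergence is uniform, $J\,dx=d\alpha$ passes to the limit. At each of the remaining points, the Jacobians leave an atom whose mass is $4\pi$ times a local degree. Since $e-J\to0$ uniformly, the energy densities have the same limit, and these degrees are positive. We list the points $a_i$ according to their degrees.

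Outside $\bar B_1$ the maps $v_n$ take values in a hemisphere. So $|R|\le1$ there, and all $a_i\in\bar B_1$. We have $t_n\to0$. Applying Lemma \ref{ext} at a fixed small $r$ and then letting $r\to0$, we see that $y_*(t_n)\to y_0$. The same lemma now gives $R(\infty)=0$. Finally, \eqref{degree} on a large disc gives $\deg R+m=k$.

(b) The proof of Lemma \ref{osc} shows that the points \eqref{ydef} tend to $y_0$. After rescaling by $\Lambda_n$, the centered coordinate tends to $z-\eta$. So for fixed $K$, bounded convergence shows that $\Lambda_n^{-2}\int_0^{K\Lambda_n}\aaa\,r\,dr$ tends to the integral \eqref{mdef} over $0<r<K$.

It remains to bound the tail. Let $\hat w=w-w_{-1}e^{-i\theta}$. For $r\ge r_1$, Lemma \ref{ident}(b) gives
\[
|\aaa(r)|\lesssim\|\hat w\|_\theta^2+W^3\|\hat w\|_\theta\lesssim\|\hat w\|_\theta^2+W^6 .
\]
Proposition \ref{wmodes} gives $\|\hat w\|_\theta\lesssim\Lambda^2r^{-2}+r+\Lambda\ell$. Using \eqref{W0}, we obtain for $K\ge C_2$
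\[
\int_{K\Lambda}^{2\rho}|\aaa|\,r\,dr\lesssim\frac{\Lambda^2}{K^2}+\rho^4+\Lambda^2\ell^2\rho^2+\Lambda^3\ell^6\rho^2=\Lambda^2\big(K^{-2}+o(1)\big).
\]
Let $n\to\infty$ and then $K\to\infty$.
\end{proof}

It remains to eliminate the center. When $\lambda(t)\le\Lambda$, put
\[
\mu_\Lambda(t)=\Lambda^{-2}\min_{|\xi-\xi(t)|\le L\Lambda}M_\Lambda(\xi,t).
\]

\begin{lemma}\label{mu}
Let $\Lambda$ be small, and suppose that $\lambda(t)\le\Lambda$ on $[t',t'']$. Then
\[
|\mu_\Lambda(t'')-\mu_\Lambda(t')|\lesssim\ell\,(t''-t')+\sqrt{t''-t'} .
\]
\end{lemma}

\begin{proof}
For small $\Lambda$ and any $t$ with $\lambda(t)\le\Lambda$, we have
\begin{equation}\label{coercive}
M_\Lambda(\xi,t)>M_\Lambda(\xi(t),t)\qquad\text{whenever }L_0\Lambda\le|\xi-\xi(t)|\le2L\Lambda .
\end{equation}
Otherwise Proposition \ref{limit} would produce a configuration which violates Lemma \ref{positive}(b).

Let $t_1,t\in[t',t'']$ with $|t-t_1|\le\Lambda$. The point $\xi(t)$ lies in the convex hull of $S(t)$, so Lemma \ref{speed} gives $|\xi(t)-\xi(t_1)|\le2C_1\Lambda$. By \eqref{scales}, the disc $\bar B_{L\Lambda}(\xi(t_1))$ contains $\bar B_{L_0\Lambda}(\xi(t))$ and is contained in $\bar B_{2L\Lambda}(\xi(t))$. By \eqref{coercive}, $\Lambda^2\mu_\Lambda(t)$ is then the minimum of $M_\Lambda(\cdot,t)$ over this fixed disc, all of whose points are admissible.

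Proposition \ref{slow} therefore bounds the increment of $\mu_\Lambda$ on any subinterval of length at most $\Lambda$ by $C\int(\ell+\|D\psi\|_{L^2})\,dt$. Sum over such subintervals, and use the Cauchy--Schwarz inequality and \eqref{norm}.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{s6}

\noindent{\bf Proof of Theorem \ref{thm}.} We have already seen that $E_p=4\pi k$. For large $j$, let
\[
t_j=\sup\{t<0:\ \lambda(t)\ge2^{-j}\},\qquad\Lambda_j=C_12^{-j}.
\]
Then $t_j\uparrow0$. Upper semicontinuity gives $\lambda(t_j)\ge2^{-j}$. For $t>t_j$ we have $\lambda(t)<2^{-j}$, and Lemma \ref{speed} with $t_0\downarrow t_j$ gives $\lambda(t_j)\le\Lambda_j$. Thus $\lambda\le\Lambda_j$ on $[t_j,0)$. We claim that
\begin{equation}\label{claim}
\liminf_{j\to\infty}\mu_{\Lambda_j}(t_j)\le0 .
\end{equation}

Suppose instead that $\mu_{\Lambda_j}(t_j)\ge c>0$ for all large $j$. Fix an integer $N\ge1$ with $C_04^{-N}\le c/2$. We have $\lambda(t_{j+N})\le2^{-N}\Lambda_j$. Apply Proposition \ref{limit} at the times $t_{j+N}$ with the scales $\Lambda_j$. Every configuration obtained in this way satisfies the hypothesis of Lemma \ref{positive}(c) with $\varepsilon=2^{-N}$. Hence
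\[
\limsup_{j\to\infty}\mu_{\Lambda_j}(t_{j+N})\le\frac c2 .
\]
Since $\log(1/\Lambda_j)\le j$, Lemma \ref{mu} gives, for all large $j$,
\[
\frac c4\lesssim j\,(t_{j+N}-t_j)+\sqrt{t_{j+N}-t_j}\,.
\]
The last term tends to zero, so $t_{j+N}-t_j\gtrsim1/j$. But $\sum_j(t_{j+N}-t_j)\le Nt_*<\infty$. This contradiction proves \eqref{claim}.

Take a subsequence which realizes the lower limit in \eqref{claim}, and apply Proposition \ref{limit} at the times $t_j$ with the scales $\Lambda_j$. We obtain a configuration and a point $\eta$ with $\mm(\eta)\le0$. By Lemma \ref{positive}(a), $R=b/(z-\eta)$ and all $a_i=\eta$.

Suppose that $b=0$. Then the rescaled maps tend to $y_0$ locally uniformly in $\C\setminus\{\eta\}$. The rescaled sets $S(t_j)$ lie in $\bar B_1$, so they shrink to $\eta$. This contradicts $\lambda(t_j)\ge\Lambda_j/C_1$. Hence $b\ne0$, and there are exactly $k-1$ points $a_i$.

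Along this subsequence the theorem holds with $U=w_{y_0}^{-1}(b/z)$, centers $\xi(t_j)+\Lambda_j\eta$ and scales $\Lambda_j$. Indeed, $\Lambda_j\le C_1\lambda(t_j)\le C_1^2|t_j|$ by Lemma \ref{speed}. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{cor}.} Along some sequence of times, all of $E_p$ is carried by bubbles of one orientation. So Theorem \ref{thm} applies. Let $t_n$, $\xi_n$, $\lambda_n$ be the sequences that it provides, and let $\nu$ be the limit measure. Pass to a subsequence of $t_n$ which has a decomposition without nesting into bubbles $U_1,\dots,U_m$.

The mass of $\nu$ is all of $E_p$. So in the rescaling by $(\xi_n,\lambda_n)$ no bubble $U_i$ can lose mass to infinity, which means that $|\xi_n^i-\xi_n|+\lambda_n^i\lesssim\lambda_n$ for each $i$. If $\lambda_n^i/\lambda_n\to0$ for all $i$, then $\nu$ would be purely atomic, which it is not. So along a subsequence $\lambda_n^i\gtrsim\lambda_n$ for some $i$. The separation condition then forces $m=1$.

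It follows that $\nu$ is the image of $\frac12|\nabla U_1|^2dx$ under an invertible affine map. Hence $\nu$ has no atom, and $k=1$. \qed

\appendix

\section{Computations for the barriers}\label{app}

Recall that $\pp_t\lambda_s=-1$. Direct differentiation gives
\[
\mathcal L_1\Big(\frac{\lambda_s}r\Big)=-\frac1r,\qquad
\mathcal L_1\Big(-\frac{\lambda_s^2}{r^2}\Big)=\frac{2\lambda_s}{r^2}+\frac{3\lambda_s^2}{r^4},\qquad
\mathcal L_1\Big(r\log\frac1r\Big)=\frac2r .
\]
So the first function in \eqref{barriers} satisfies $\mathcal L_1\Gamma_1\ge r^{-1}+3\lambda_s^2r^{-4}$. Similarly,
\[
\mathcal L_2\Big(\frac{\lambda_s^2}{r^2}\log\frac r\Lambda\Big)=\frac{4\lambda_s^2}{r^4}-\frac{2\lambda_s}{r^2}\log\frac r\Lambda,\qquad
\mathcal L_2\lambda_s=-1+\frac{4\lambda_s}{r^2},\qquad
\mathcal L_2\Big(r^2\log\frac1r\Big)=4 .
\]
In $\mathcal R$ we have $0\le\log(r/\Lambda)\le\ell\le\ell^2$. Therefore
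\[
\mathcal L_2\Gamma_2\ge\frac{4\lambda_s^2}{r^4}+\ell^2\Big(\frac{2\lambda_s}{r^2}+3\Big).
\]
On $r=C_2\lambda_s$ we have $\Gamma_1\ge(2C_2)^{-1}$ and $\Gamma_2\ge C_2^{-2}\log C_2$. On $r=r_0$ both functions are at least $r_0^2\log(1/r_0)$.

\end{document}
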